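\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,mathtools,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\dC}{\mathbb{C}}
\newcommand{\dE}{\mathbb{E}}
\newcommand{\dP}{\mathbb{P}}
\newcommand{\dR}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\IND}{\mathbf{1}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\veps}{\varepsilon}
\newcommand{\OL}[1]{\overline{#1}}

\title[The planar Coulomb gas near the Laughlin temperature]
{A uniform spectral gap for the planar Coulomb gas at and near the
Laughlin temperature}
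\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We consider $N$ Brownian particles in the plane with quadratic confinement
  and logarithmic repulsion, in the random matrix scaling, at inverse
  temperature $\beta$. A spectral gap on symmetric observables, uniform in
  $N$, was recently obtained for $\beta\leq2$, the range in which a $\dbar$
  estimate suffices. We prove such a gap for every $\beta$ in an interval
  $[\beta_0,6]$ with $\beta_0<6$. The endpoint is the plasma of Laughlin's
  wave function at filling $1/3$. On the whole interval, the gas has neither
  positional nor orientational long-range order. The proof takes as input the
  recent Fock space inequality for Haldane's pseudopotential. We show that the
  Dirichlet form of the gas controls this quantum energy, and that the
  inequality survives the singular and long-range change of weight which moves
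  $\beta$ away from $6$.
\end{abstract}

\maketitle

{\footnotesize\tableofcontents}

\section{Introduction and statement of the results}

\subsection{The model}

Let $N\geq2$ and let $D\subset\dC^N$ be the set of configurations of $N$
distinct points. Bolley, Chafaï and Fontbona \cite{BCF} studied the diffusion
\begin{equation}\label{eq:SDE}
  \dd X_t=\sqrt{2\frac{\alpha_N}{\beta_N}}\,\dd B_t-\alpha_N\nabla H(X_t)\,\dd t,
  \qquad
  H(x)=\frac1N\sum_i|x_i|^2+\frac1{N^2}\sum_{i<j}\log\frac1{|x_i-x_j|^2},
\end{equation}
where $B$ is a standard Brownian motion of $\dC^N$. They proved that it stays
in $D$ forever. We work in the random matrix scaling $\beta_N=\beta N^2/2$, in
which the reversible law is
\[
  \dd P^N\propto\e^{-\frac{\beta N}2\sum_i|x_i|^2}|\Delta(x)|^\beta\,\dd x,
  \qquad \Delta(x):=\prod_{i<j}(x_i-x_j).
\]
In the microscopic variables $z=\sqrt{\beta N/2}\,x$ it becomes
$\dd\mu\propto|\Delta(z)|^\beta\e^{-|z|^2}\dd z$, the two-dimensional
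one-component plasma. The case $\beta=2$ is the complex Ginibre ensemble. The
case $\beta=6$ is the law of the electrons in Laughlin's state for the
fractional quantum Hall effect at filling $1/3$, see \cite{Laughlin}.

\subsection{Long-time behavior}

A Poincaré inequality for $P^N$ is proved in \cite{BCF} for each fixed $N$,
and it is asked there whether equilibrium is approached at a rate independent
of $N$, the natural speed being $\alpha_N=N$. On the line this follows from
convexity \cite{CL}. In the plane, Suzuki \cite{Suzuki} and Chafaï
\cite{Chafai} recently found the exact spectral gap on symmetric observables
for $\beta=2$, and the complex-analytic argument covers $\beta\leq2$, see
Rosenzweig \cite{Rosenzweig}. For the high temperature scaling
$\beta_N\asymp N$ we refer to \cite{BM,Rosenzweig}. We know of no published
bound uniform in $N$ for any $\beta>2$. None is expected for large $\beta$,
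since simulations indicate that the gas freezes near $\beta=140$, see
\cite{CLWH}. Our main result is the following.

\begin{theorem}[Uniform spectral gap]\label{th:gap}
  There exist $\beta_0<6$ and $c,C>0$ such that for all $\beta\in[\beta_0,6]$,
  all $N\geq2$, and all symmetric $\mathcal C^1$ functions $f:\dC^N\to\dR$
  which are bounded with bounded gradient,
  \begin{equation}\label{eq:PI}
    \Var_{P^N}(f)\leq\frac CN\,\dE_{P^N}(|\nabla f|^2).
  \end{equation}
  Consequently, if $X_0$ is exchangeable, then the law $P^N_t$ of $X_t$
  satisfies
  \begin{equation}\label{eq:chi}
    \chi^2(P^N_t\|P^N)\leq\e^{-c\alpha_Nt/N}\chi^2(P^N_0\|P^N),\qquad t\geq0.
  \end{equation}
\end{theorem}

The order in $N$ is optimal, since $\sum_ix_i$ is an eigenfunction of the
generator with eigenvalue $-2\alpha_N/N$. Symmetry is needed, as the test
function $\mathrm{Re}\,x_1$ shows. Theorem \ref{th:gap} is proved in Section
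\ref{se:gap}. It has the following consequence at equilibrium, which is proved
in Section \ref{se:order}.

\begin{theorem}[Absence of long-range order]\label{th:order}
  Let $\beta\in[\beta_0,6]$ and $h,\psi\in\mathcal C^1_c(\dC,\dC)$. Then,
  uniformly in $N$,
  \[
    \Var_\mu\Big(\sum_ih(z_i)\Big)\leq C\!\int\!|\nabla h|^2,
    \qquad
    \Var_\mu\Big(\sum_{i\neq j}h(z_i)\psi(z_j-z_i)\Big)
    \leq C_\psi\!\int\!(|h|^2+|\nabla h|^2).
  \]
\end{theorem}

Take for $h$ a plane wave cut off at scale $\ell\geq1$, or take for $h$ a
radial cutoff at that scale and $\psi(z)=\psi_0(|z|)z^6$. We get the
positional and the bond-orientational order parameters. Their variances are
$O(\ell^2)$, whereas a crystal with random position and orientation would give
$\ell^4$.

\subsection{A gap for antisymmetric polynomials}

For a pair $p=\{i,j\}$ with $i<j$ we set $Z_p=(z_i+z_j)/2$ and
$w_p=(z_i-z_j)/2$. If $U$ is holomorphic in $w_p$, then
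\[
  U_p:=w_p\,\frac{\partial U}{\partial w_p}\Big|_{w_p=0}
\]
is its linear Taylor term, with $Z_p$ and the other particles held fixed. Let
$\Theta_p$ be obtained from $\Delta$ by deleting the factor $z_i-z_j$ and
replacing $z_i$ and $z_j$ by $Z_p$. With $a:=3-\beta/2$, we define
\[
  \dd\nu=|\Delta|^{-2a}\e^{-|z|^2}\dd z,\qquad
  \dd\nu_p=|\Theta_p|^{-2a}\e^{-|z|^2}\dd z,\qquad
  T(F)=\sum_p\int|F_p|^2\,\dd\nu_p .
\]
An antisymmetric polynomial $F$ satisfies $T(F)=0$ if and only if it is
divisible by $\Delta^3$. For $a=0$, the form $T$ is the energy of Haldane's
pseudopotential \cite{Haldane}. Its spectral gap was a long-standing
conjecture, see \cite[App.~A]{Rougerie}. We use the following recent result.
Apart from classical facts, it is our only input.

\begin{theorem}[Fock space inequality, quoted from \cite{OAI1}]\label{th:input}
  Let $\mathcal V_Q$ be the representation of $\mathrm{SU}(2)$ of spin $Q/2$.
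  On $\bigwedge^N\mathcal V_Q$, let $\sH_Q$ be the sum over $i<j$ of the
  orthogonal projections onto total spin $Q-1$ for the particles $i$ and $j$.
  There exists $Q_0$ such that $\sH_Q^2\geq\frac1{25}\sH_Q$ for all
  $Q\geq Q_0$ and all $N$.
\end{theorem}

The reference \cite{OAI1} is a preprint, and its proof rests on a finite
certificate. It has been formalized in Lean, as reported in \cite{Gao}, and
further lower bounds are given in \cite{Gao,SK}. Only the existence of a
positive constant matters here. For $a>0$ the measure $\nu$ is no longer a
product, and the formalism of creation and annihilation operators is lost. The
gap nevertheless persists.

\begin{theorem}[Gap for a fractional weight]\label{th:frac}
  There exists $a_0>0$ such that for all $a\in[0,a_0]$, all $N\geq2$ and all
  antisymmetric polynomials $F$,
  \[
    \inf_S\int|F-\Delta^3S|^2\,\dd\nu\leq100\,T(F),
  \]
  where $S$ runs over the symmetric polynomials.
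\end{theorem}

Theorem \ref{th:frac} is proved in Section \ref{se:frac}. For $a=0$ it reduces
to Lemma \ref{le:plane}, so that the case $\beta=6$ of Theorem \ref{th:gap}
does not need that section.

\subsection{Comments and open problems}

\subsubsection{The barrier at $\beta=2$}

The argument of \cite{Chafai,Suzuki} has two steps. First, $f$ lies within
$C\|\dbar f\|$ of a holomorphic function. Second, a real function which is
close to an entire function is close to a constant. We borrow both steps. For
$\beta>2$, however, the holomorphic function may have poles, because
$\sum_{i<j}(z_i-z_j)^{-2}$ belongs to $L^2(\mu)$. The form $T$ measures these
poles. We control it by the full gradient of $f$. The difficulty is that a
colliding pair feels a field created by all the other particles, for which we
have no bound uniform in $N$. Lemma \ref{le:pair} is insensitive to this
field.

\subsubsection{Stability of the gap}

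The stability of the Laughlin gap under one-particle perturbations is studied
in \cite{OAI2,LZ}, and the idea of exploiting Theorem \ref{th:input} by
discarding particles is present in this line of work. Our perturbation
$|\Delta|^{-2a}$ is a singular pair interaction of infinite range. We expand
the square of the Hamiltonian, in the spirit of Knabe \cite{Knabe} and of
\cite{OAI1}. We then localize by freezing a random subset of the particles.
The distant particles act through the modulus of a holomorphic function, which
can be absorbed exactly, so that only a bounded number of particles have to be
treated as a perturbation.

\subsubsection{Other temperatures}

Our $\beta_0$ is not explicit and is presumably very close to $6$. The method
gives no monotonicity in $\beta$, and we do not treat $2<\beta<\beta_0$ or
$\beta>6$. It is natural to expect \eqref{eq:PI} throughout the fluid phase;
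see \cite{BL} about the existence of such a phase. We also leave open the
logarithmic Sobolev inequality for $\beta\in[\beta_0,6]$.

\section{Useful formulas and estimates}

From now on $a\in[0,1/10]$ and $\gamma:=1/25$. Unless stated otherwise,
$\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\nu)$. The letter
$C$ denotes absolute constants, and subscripts indicate a dependence on
parameters. We write $o(1)$ for a quantity which tends to $0$ as $a\to0$ when
the auxiliary parameters ($R$, and later $L,\veps,m$) are fixed,
\emph{uniformly in $N$ and in the polynomial $F$}. We write $\delta_R$ for
quantities which depend only on $R$ and tend to $0$ as $R\to\infty$. Sums over
$p,q$ run over ordered couples of pairs.

We give the formulas for $p=\{1,2\}$ and often drop the index $p$. The other
pairs are obtained by relabelling. The remaining particles are denoted by
$y=(y_k)_{k\geq3}$, and $\xi_k:=(y_k-Z)^2$. Then
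\begin{equation}\label{eq:vdm}
  \Delta=2w\,\Theta\prod_k\Big(1-\frac{w^2}{\xi_k}\Big),\qquad
  \Theta=\Delta(y)\prod_k\xi_k,\qquad
  (\Delta S)_p=2w\,\Theta\,S(Z,Z,y).
\end{equation}
A function $U$ has \emph{degree} $d\in\mathbb Z$ if
$U(\e^{it}z)=\e^{idt}U(z)$. Functions of different degrees are orthogonal for
any rotation invariant measure.

\begin{lemma}[Holomorphic projection]\label{le:dbar}
  Let $\Pi$ be the orthogonal projection of $L^2(\nu)$ onto its subspace of
  entire functions. It preserves the degree and the antisymmetry, and for
  $U\in\mathcal C^1(D)\cap L^2(\nu)$,
  \[
    \|U-\Pi U\|^2\leq2\|\dbar U\|^2:=2\sum_l\|\partial U/\partial\bar z_l\|^2 .
  \]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{le:dbar}]
  The set $D$ is pseudoconvex, and on it the Levi form of
  $|z|^2+2a\log|\Delta|$ is the identity. Hörmander's estimate
  \cite[Lem.~4.4.1]{Hormander} gives $U'$ with $\dbar U'=\dbar U$ on $D$ and
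  $\|U'\|^2\leq2\|\dbar U\|^2$. Since $a\geq0$, the holomorphic function
  $U-U'$ is locally square integrable on $\dC^N$ for the Lebesgue measure, so
  it is entire. Finally $\nu$ is invariant under rotations and permutations.
\end{proof}

\begin{lemma}[From the sphere to the plane]\label{le:plane}
  Let $a=0$. On antisymmetric polynomials of a given degree,
  $\sH F:=\sum_pF_p$ is the self-adjoint operator of the form $T$, and its
  nonzero eigenvalues are at least $\gamma$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{le:plane}]
  For the Gaussian measure, $F\mapsto F_p$ is an orthogonal projection. On
  polynomials which are antisymmetric in $p$, its kernel consists of the
  multiples of $w_p^3$. Realize $\mathcal V_Q$ as the polynomials of degree at
  most $Q$, the monomials $z^l$ being orthogonal with squared norms
  $\pi Q^l/\binom Ql$. The projection onto spin $Q-1$ then has the same
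  kernel. For fixed $N$ and a fixed total degree, the inner product converges
  to the Gaussian one as $Q\to\infty$, hence $\sH_Q\to\sH$ in finite
  dimension. It remains to use Theorem \ref{th:input}.
\end{proof}

The next lemma uses the isotropic averaging argument, which goes back to Lieb
and was developed for Coulomb gases by Thoma \cite{Thoma}.

\begin{lemma}[Density bounds]\label{le:density}
  Consider a symmetric probability density on $\dC^n$ of the form
  $\e^{-|y|^2}|\Delta(y)|U(y)$, where $U$ is a finite product of positive
  powers of moduli of entire functions. Its correlation functions satisfy
  $\rho_k\leq C_0^k$, with $C_0$ an absolute constant. If moreover
  $U(y)/\prod_i|y_i-Z|^3$ is such a product for some $Z\in\dC$, then
  $\rho_k(y_1,\ldots,y_k)\leq C_0^k\prod_{i\leq k}\min(1,|y_i-Z|)^3$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{le:density}]
  The hypotheses are preserved by conditioning on some of the points, so it is
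  enough to bound $\rho_1$. Call $\varphi$ the density. Since $\log U$ is
  subharmonic in $y_1$, Jensen's inequality gives
  \[
    \frac1{2\pi}\int_0^{2\pi}\!\varphi(y_1+4\e^{it},y_2,\ldots,y_n)\,\dd t
    \geq\e^{-16}\varphi(y)\prod_{k\neq1}\max\Big(1,\frac4{|y_1-y_k|}\Big).
  \]
  Let $n_x$ be the number of points in the disc $B(x,1)$, and let
  $s=\sup_x\dE n_x\leq n$. Integrating over $y_1\in B(x,1)$ and over the other
  variables, we get $\dE[n_x2^{n_x-1}]\leq Cs$. By convexity
  $s2^{s-1}\leq Cs$, so that $s\leq C$. As $\varphi\,\e^{|y_1-x|^2}$ is
  subharmonic in $y_1$, it follows that $\rho_1(x)\leq C\,\dE n_x\leq C$.
  Under the additional hypothesis, $\varphi\,\e^{|y_1-Z|^2}|y_1-Z|^{-3}$ is
  subharmonic too. For $|y_1-Z|\leq1$ we bound it by its mean over the circle
  of center $y_1$ and radius $2$, and we integrate in the other variables.
\end{proof}

\subsection*{The law seen from a pair}

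Let $F$ be an antisymmetric polynomial with $T(F)=1$, and let $\dP$ be the
probability measure $\binom N2|F_{\{1,2\}}|^2\,\dd\nu_{\{1,2\}}$. If $X_p$ is
attached to each pair by relabelling, then
$\sum_p\int X_p|F_p|^2\dd\nu_p=\dE X$. By \eqref{eq:vdm}, under $\dP$ the
variable $w$ is independent of $(Z,y)$ and has density
$\frac4\pi|w|^2\e^{-2|w|^2}$. Given $Z$, the law of $y$ satisfies both
hypotheses of Lemma \ref{le:density}. Expanding the products, we get for
$\phi,h\geq0$
\begin{equation}\label{eq:mom}
  \begin{gathered}
    \dE\Big[\prod_k(1+h(y_k))\,\Big|\,Z,w\Big]\leq\e^{C_0\int h},\\
    \dE\Big[\sum_k\phi(y_k)\prod_{l\neq k}(1+h(y_l))\,\Big|\,Z,w\Big]
    \leq C_0\,\e^{C_0\int h}\!\int\!\phi(t)\min(1,|t-Z|)^3\,\dd t .
  \end{gathered}
\end{equation}

Fix $R\geq2$. Let $n$ be the number of indices $k$ with $|y_k-Z|\leq12R$, so
that $\dE n\leq CR^2$ and $\dE n^2\leq CR^4$. With $k$ and $l$ restricted to
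these indices, and with $\ell(t)=1+\sum_{c\in\{z_1,z_2,Z\}}|\log|t-c||$, we
set
\[
  \cL=1+|\log|w||+\sum_k\ell(y_k)
  +\max_{k\neq l}\Big(\ell\Big(\frac{y_k+y_l}2\Big)+|\log|y_k-y_l||\Big).
\]
Then $\dE[\e^{\cL/10};|w|\leq2R]\leq C_R$. Indeed, after Hölder's inequality
with three factors, the sum is handled by \eqref{eq:mom}, and the maximum by a
union bound and $\rho_2\leq C_0^2$. We call a factor \emph{tame} if it equals
$\e^{aY}$ with $|Y|\leq A\cL$, where $A$ depends only on the auxiliary
parameters. On $\{|w|\leq2R\}$, a tame factor is within $o(1)$ of $1$ in
$L^s(\dP)$ for every finite $s$, and all the moments of $n\leq\cL$ are
bounded.

For overlapping pairs we set $d_{pq}=1+|w_p|+|w_q|$ and
$\Omega_p=\sum_{q:|p\cap q|=1}d_{pq}^2\,\e^{(|w_p|^2-|w_q|^2)/2}$. By the
Cauchy--Schwarz inequality, for all nonnegative numbers $u_p,v_p$,
\begin{equation}\label{eq:three}
  \sum_{|p\cap q|=1}d_{pq}^2\,u_pv_q
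  \leq\Big(\sum_p\Omega_pu_p^2\Big)^{1/2}\Big(\sum_p\Omega_pv_p^2\Big)^{1/2}.
\end{equation}
Since
$\Omega\leq C(1+|w|)^2\e^{|w|^2/2}\sum_{i=1,2}\sum_k\e^{-|y_k-z_i|^2/10}$,
Lemma \ref{le:density} gives $\dE\Omega^2\leq C$.

\subsection*{A test function}

Let $\eta:\dC\to[0,1]$ be smooth and radial, equal to $1$ on $B(0,R)$,
supported in $B(0,2R)$, with $|\nabla\eta|\leq1$. Set
$\sigma=\dE\eta(w)\geq1/2$, so that $1-\sigma\leq\delta_R$. Let
$\zeta_k=\zeta(|y_k-Z|/R)$, where $\zeta:\dR\to[0,1]$ is a fixed smooth
function equal to $0$ on $[0,4]$ and to $1$ on $[5,\infty)$. For $|w|\leq2R$
we define, with the principal branch,
\[
  M=\prod_k\Big(1-\frac{w^2}{\xi_k}\Big)^{a\zeta_k},\qquad
  J=|2w|^{2a}\prod_k\Big|1-\frac{w^2}{\xi_k}\Big|^{2a(1-\zeta_k)} .
\]
The factor $M$ is holomorphic and nonvanishing in $w$, and $M=1+O(w^2)$. The
factor $J$ is tame, and
\begin{equation}\label{eq:MJ}
  |M_p|^2J_p\,\dd\nu=\dd\nu_p,\qquad
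  J\leq J^*:=(4R)^{2a}\prod_{k:|y_k-Z|\leq5R}\Big(1+\frac{4R^2}{|\xi_k|}\Big)^{2a}.
\end{equation}
Here and in $G_p$ below, the index $p$ is only a label. We set
\[
  G_p=\eta(w_p)M_pJ_pF_p,\qquad G=\sum_pG_p .
\]
The function $G$ is antisymmetric, and the map $F\mapsto G$ is linear and
preserves the degree. Since $\xi_k$ divides $F_p$, we have
$G\in\mathcal C^1(D)$. By \eqref{eq:MJ},
\begin{equation}\label{eq:G}
  |G_p|^2\,\dd\nu=\eta^2J_p|F_p|^2\,\dd\nu_p,\qquad
  \OL{G_p}\,\dd\nu=\eta\,M_p^{-1}\OL{F_p}\,\dd\nu_p .
\end{equation}
In particular $G\in L^2(\nu)$. If $U$ is holomorphic in $w_p$ on $B(0,2R)$,
then integrating first in $w_p$ gives
\begin{equation}\label{eq:repro}
  \int U\,\OL{G_p}\,\dd\nu=\sigma\int U_p\,\OL{F_p}\,\dd\nu_p .
\end{equation}

\begin{lemma}[The test function is almost holomorphic]\label{le:almost}
  We have $\|\dbar G\|^2\leq\delta_R+o(1)$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{le:almost}]
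  The function $\log(MJ)$ is the sum of $2a\log|2w|$ and of one term for each
  $k$. This term is holomorphic in all the variables if $|y_k-Z|>5R$. It has
  derivatives bounded by $C_Ra$ if $4R\leq|y_k-Z|\leq5R$. Otherwise it equals
  $2a\log(|y_k-z_1||y_k-z_2|/|y_k-Z|^2)$. Thus
  $\partial G_p/\partial\bar z_l$ vanishes unless $|w_p|\leq2R$ and
  $|z_l-Z_p|\leq5R$. Given $l$, the number of such pairs is at most
  $(n_p+2)^2$, for any one $p$ among them. By the Cauchy--Schwarz inequality
  and \eqref{eq:MJ},
  \begin{multline*}
    \|\dbar G\|^2\leq C\,\dE\big[(n+2)^2J;\,R\leq|w|\leq2R\big]\\
    +C_Ra^2\,\dE\Big[(n+2)^3J\Big(\frac1{|w|^2}
    +\sum_{k:|y_k-Z|\leq5R}\ \sum_{c\in\{z_1,z_2,Z\}}\frac1{|y_k-c|^2}\Big);\,|w|\leq2R\Big].
  \end{multline*}
  The first term is at most $CR^4\,\dP(|w|\geq R)+o(1)$. The second one is
  absent if $a=0$. Otherwise we use $(n+2)^3\leq C2^n$, \eqref{eq:MJ} and
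  \eqref{eq:mom}. The contributions of $|w|^{-2}$ and of $c=Z$ to the
  expectation are at most $C_R$. For $c\in\{z_1,z_2\}$, the $k$-th factor of
  $J$ is at most $C_R|y_k-c|^{2a}|y_k-Z|^{-4a}$, which gives a contribution at
  most $C_R\int_{|t|\leq7R}|t|^{2a-2}\dd t\leq C_R/a$. So the second term is
  at most $C_Ra$.
\end{proof}

\section{Proof of Theorem \ref{th:gap}}\label{se:gap}

In this section $R=2$. We start with an inequality in one complex variable.
Its point is that $\sum_k1/\xi_k$, which is not absolutely summable on the
scale of the whole gas, does not appear in the constant.

\begin{lemma}[One pair]\label{le:pair}
  Fix $(Z,y)$ with all $\xi_k\neq0$, and set
  \[
    g(\xi)=\prod_k\Big(1-\frac\xi{\xi_k}\Big)^{3-a\zeta_k},\qquad
    \psi(w)=w^2g(w^2),\qquad
    r^{-4}=4\Big(1+\sum_k|\xi_k|^{-2}\Big).
  \]
  For $f\in\mathcal C^1(\dC,\dR)$, the integral
  $\Lambda=\int f\psi\,|w|^2\eta\,\e^{-2|w|^2}\dd w$ satisfies
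  \[
    |\Lambda|^2\leq Cr^{-2}\int_{|w|\leq2R}|w|^2|\psi|^2|\nabla f|^2\,\dd w .
  \]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{le:pair}]
  Let $I(\rho)$ and $K(\rho)$ be the means of $f\psi$ and of
  $|\psi||\nabla f|$ on the circle $w=\rho\e^{it}$, for $0<\rho\leq2R$. Since
  $\psi$ is holomorphic, $I'(\rho)$ is the mean of $2\e^{-it}\psi\,\dbar f$.
  Hence $|I'|\leq K$.

  Now let $\rho\leq r$. For $|\xi|\leq r^2$ we have
  $\sum_k|\xi/\xi_k|^2\leq1/4$. Since $|\log(1-s)+s|\leq|s|^2$ for
  $|s|\leq1/2$, we can write $g(\xi)=\e^{A\xi+h(\xi)}$ with $A\in\dC$ and
  $|h|\leq3/4$. Let $\xi_*$ minimize $\mathrm{Re}(A\xi)$ on the circle
  $|\xi|=\rho^2$, and let $\Gamma$ be the primitive of $g$ which vanishes at
  $\xi_*$. For $\xi$ on this circle, $\mathrm{Re}(A\,\cdot)$ is nondecreasing
  along the chord from $\xi_*$ to $\xi$. Therefore, whatever the value of $A$,
  \[
    |\Gamma(\xi)|\leq2\rho^2\e^{3/4}|\e^{A\xi}|\leq2\e^{3/2}|\xi g(\xi)|.
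  \]
  As $\partial_t\Gamma(w^2)=2i\psi(w)$, an integration by parts in $t$ gives
  $|I(\rho)|\leq C\rho K(\rho)$.

  Averaging this bound over $[r/2,r]$ and using $|I'|\leq K$, we get
  $|I(\rho)|\leq C\int_{r/2}^{2R}K$ for $\rho\geq r$. Since $r\leq1$, it
  follows that
  \[
    |\Lambda|\leq C\int_0^r\rho^4K\,\dd\rho+C\int_{r/2}^{2R}K\,\dd\rho
    \leq\frac Cr\Big(\int_0^{2R}\rho^3K^2\,\dd\rho\Big)^{1/2},
  \]
  and one more application of the Cauchy--Schwarz inequality concludes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:gap}]
  We take $a\leq a_0$ small enough to have $\|\dbar G\|\leq C$ in Lemma
  \ref{le:almost}. We work in the microscopic variables and set
  \[
    u=f\Delta^3,\qquad\cE=\int|\nabla f|^2|\Delta|^\beta\e^{-|z|^2}\dd z .
  \]
  The function $u$ is antisymmetric, and Lemma \ref{le:dbar} gives
  $\|u-\Pi u\|^2\leq\cE/2$.

  \emph{Step 1: pairing with the test function.} Let $F$ be an antisymmetric
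  polynomial with $T(F)=1$. Write $F_p=w\Phi(Z,y)$ and
  $\omega=|\Theta|^{-2a}\e^{-2|Z|^2-|y|^2}$. By \eqref{eq:vdm} and
  \eqref{eq:G},
  \[
    \langle u,G_p\rangle=32\int\OL\Phi\,\Theta^3\Lambda\,\omega\,\dd Z\,\dd y,
  \]
  where $\Lambda$ is as in Lemma \ref{le:pair}, with $f$ seen as a function of
  $w$. Let $X=r^{-2}J^*(n+1)$. By \eqref{eq:mom} we have $\dE r^{-4}\leq C$,
  because $|t|^{-4}\min(1,|t|)^3$ is integrable on $\dC$, and also
  $\dE[(J^*)^2(n+1)^2]\leq C$. Hence $\dE X\leq C$. Moreover \eqref{eq:vdm}
  and \eqref{eq:MJ} give
  \[
    64\,|\Theta|^6|w|^2|\psi|^2\,\omega\,\e^{-2|w|^2}=J|\Delta|^\beta\e^{-|z|^2}.
  \]
  By the Cauchy--Schwarz inequality and Lemma \ref{le:pair},
  \begin{align*}
    |\langle u,G\rangle|^2
    &\leq C\,\dE[X]\sum_p\int|\Theta|^6|\Lambda|^2X^{-1}\omega\,\dd Z\,\dd y\\
    &\leq C\sum_{p=\{i,j\}}\int_{|w_p|\leq2R}
    \frac{|\nabla_if|^2+|\nabla_jf|^2}{n_p+1}\,|\Delta|^\beta\e^{-|z|^2}\dd z .
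  \end{align*}
  Given $i$, the number of pairs $p\ni i$ with $|w_p|\leq2R$ is at most
  $n_p+1$, for each of them. Thus $|\langle u,G\rangle|^2\leq C\cE$. Since
  $\langle\Pi u,G\rangle=\langle u,G\rangle-\langle u-\Pi u,G-\Pi G\rangle$,
  Lemma \ref{le:dbar} then gives
  \begin{equation}\label{eq:dual}
    |\langle\Pi u,G\rangle|^2\leq C\cE .
  \end{equation}

  \emph{Step 2: removing the poles.} Let $F^d$ be the sum of the components of
  $\Pi u$ of degree at most $d$. It is an antisymmetric polynomial, and
  $F^d\to\Pi u$ in $L^2(\nu)$. If $T(F^d)>0$, take $F=F^d/\sqrt{T(F^d)}$. By
  orthogonality of the degrees and \eqref{eq:repro},
  $\langle\Pi u,G\rangle=\langle F^d,G\rangle=\sigma\sqrt{T(F^d)}$. So
  $T(F^d)\leq C\cE$ by \eqref{eq:dual}. Applying Theorem \ref{th:frac} to
  $F^d$ and letting $d\to\infty$, we get $\inf_S\|u-\Delta^3S\|^2\leq C\cE$,
  that is,
  \[
    \inf_S\dE_\mu|f-S|^2\leq C\,\dE_\mu|\nabla f|^2,
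  \]
  where $S$ runs over the symmetric polynomials.

  \emph{Step 3: using that $f$ is real.} We argue as in \cite{Chafai,Suzuki}.
  Assume that $\dE_\mu f=0$, and decompose $f=\sum_{d\in\mathbb Z}f_d$ by
  degree. A polynomial $S$ has no component of negative degree, and its
  component of degree zero is a constant, which is orthogonal to $f_0$. Since
  $f_{-d}=\OL{f_d}$,
  \[
    \dE_\mu|f-S|^2\geq\sum_{d\leq0}\dE_\mu|f_d|^2\geq\tfrac12\Var_\mu(f).
  \]
  Hence $\Var_\mu(f)\leq C\,\dE_\mu|\nabla f|^2$, which is \eqref{eq:PI} after
  scaling.

  Finally, the process \eqref{eq:SDE} never leaves $D$ by
  \cite[Th.~1.1]{BCF}. Its semigroup is therefore associated with the closure
  of the form $\frac{\alpha_N}{\beta_N}\dE_{P^N}|\nabla f|^2$ on
  $\mathcal C^\infty_c(D)$. It preserves symmetry, and by symmetrization
  \eqref{eq:PI} extends to all symmetric elements of the form domain. Now
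  \eqref{eq:chi} follows from the spectral theorem.
\end{proof}

\section{Proof of Theorem \ref{th:order}}\label{se:order}

\begin{proof}[Proof of Theorem \ref{th:order}]
  We apply $\Var_\mu(f)\leq C\,\dE_\mu|\nabla f|^2$ to real and imaginary
  parts, together with Lemma \ref{le:density} for $\mu$. The first bound
  follows from $\rho_1\leq C_0$. For the second one, call $Y$ the double sum,
  let $v=|h|+|\nabla h|$, and write $i\sim j$ when $i\neq j$ and $z_i-z_j$
  lies in a fixed centered disc containing the support of $\psi$. Then
  $|\nabla_iY|\leq C_\psi\sum_{j\sim i}(v(z_i)+v(z_j))$, so that
  \[
    |\nabla Y|^2\leq C_\psi\sum_i\sum_{j\sim i}\sum_{k\sim i}\big(v(z_i)^2+v(z_j)^2\big).
  \]
  The bounds on $\rho_2$ and $\rho_3$ give
  $\dE_\mu|\nabla Y|^2\leq C_\psi\int v^2$.
\end{proof}

\section{Proof of Theorem \ref{th:frac}}\label{se:frac}

For disjoint pairs we set $F_{pq}=(F_p)_q=(F_q)_p$. We define $\nu_{pq}$ from
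$\nu$ by deleting from $\Delta$ the two factors internal to $p$ and to $q$,
and by setting $w_p=w_q=0$ in the other factors. For an antisymmetric
polynomial $F$ with $T(F)=1$, let
\[
  T_3=\sum_{|p\cap q|=1}\langle G_p,G_q\rangle\in\dR,\qquad
  T_4=\sum_{p\cap q=\varnothing}\int|F_{pq}|^2\,\dd\nu_{pq}\in[0,\infty).
\]
We show that $1+T_3+T_4$ is almost bounded above by the eigenvalue when $F$ is
an eigenvector of $T$, and that it is always almost bounded below by
$\gamma/2$.

From \eqref{eq:three}, \eqref{eq:G} and $\dE\Omega^2\leq C$, we get for
nonnegative $X_p,X'_p$ attached to the pairs
\begin{equation}\label{eq:threeG}
  \sum_{|p\cap q|=1}\int d_{pq}^2X_pX'_q|G_p||G_q|\,\dd\nu
  \leq C\Big(\dE[X^4J^2;|w|\leq2R]\;\dE[X'^4J^2;|w|\leq2R]\Big)^{1/4}.
\end{equation}
In particular $|T_3|\leq C+o(1)$.

\begin{lemma}[Upper bound]\label{le:upper}
  Let $F$ be an eigenvector of the form $T$, relative to $\|\cdot\|^2$, on the
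  antisymmetric polynomials of a given degree. Assume that its eigenvalue
  $\lambda$ lies in $(0,1]$ and that $T(F)=1$. Then $T_4\leq C+o(1)$ and
  \[
    1+T_3+T_4\leq\lambda+\delta_R+o(1).
  \]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{le:upper}]
  By \eqref{eq:repro} we have $\Pi G=\sigma\lambda F$, so
  $\|\Pi G\|^2=\sigma^2\lambda$. Lemmas \ref{le:dbar} and \ref{le:almost} give
  $\|G\|^2\leq\lambda+\delta_R+o(1)$. We now expand $\|G\|^2$. The diagonal
  terms add up to $\dE[\eta^2J]\geq1-\delta_R-o(1)$, and the overlapping ones
  to $T_3$.

  Let $p$ and $q$ be disjoint, and let a superscript $0$ denote evaluation at
  $w_q=0$. Set $G_p^q=G_p$ if $|Z_p-Z_q|>7R$, and
  $G_p^q=\eta(w_p)M_p^0J_p^0F_p$ otherwise. In both cases $G_p^q$ is
  holomorphic in $w_q$ on $B(0,2R)$. Since $F_p$ vanishes at $w_q=0$, its
  linear term in $w_q$ is $\eta(w_p)M_p^0J_p^0F_{pq}$. We use
  \eqref{eq:repro} for $q$, then the identity
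  $|M_p^0|^2J_p^0\,\dd\nu_q=\dd\nu_{pq}$, and we integrate in $w_p$:
  \[
    \int G_p^q\,\OL{G_q}\,\dd\nu
    =\sigma\int\eta(w_p)F_{pq}\,\OL{F_q/M_p^0}\;\dd\nu_{pq}
    =\sigma^2\int|F_{pq}|^2\,\dd\nu_{pq}.
  \]
  The product $(G_p-G_p^q)\OL{G_q}$ vanishes unless $|Z_p-Z_q|\leq7R$ and
  $|w_p|,|w_q|\leq2R$. Given one of the two pairs, this leaves at most $n^2$
  choices for the other, and on this set $G_p^q/G_p$ is tame for $p$. By the
  Cauchy--Schwarz inequality, the total error made in replacing $G_p$ by
  $G_p^q$ is at most
  \[
    \dE\big[n^2\eta^2J(\e^{C_Ra\cL}-1)^2\big]^{1/2}\,\dE\big[n^2\eta^2J\big]^{1/2}=o(1).
  \]
  Thus $1+T_3+\sigma^2T_4\leq\lambda+\delta_R+o(1)$. Since $|T_3|\leq C+o(1)$,
  $\sigma\geq1/2$ and $1-\sigma\leq\delta_R$, both claims follow.
\end{proof}

For the lower bound, we first localize Lemma \ref{le:plane}. Let $L\geq2$,
$\kappa=L^{-3}$ and $\chi(z)=(1-|z|/L)_+$. Given $x\in\dC$, we write
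$\chi_p=\chi(Z_p-x)$. For an antisymmetric holomorphic function $F$ of $k$
variables, we consider the real function
\[
  b(F)=\Big(1-\frac\gamma2\Big)\sum_p\chi_p^2|F_p|^2
  +\sum_{|p\cap q|=1}\chi_p\chi_qF_p\OL{F_q}
  +\sum_{p\cap q=\varnothing}\chi_p^2|F_{pq}|^2 .
\]

\begin{lemma}[Localization of one pair]\label{le:loc}
  There is an absolute constant $C_1$ such that, for $x=0$, for all $k\geq2$
  and all antisymmetric polynomials $F$ on $\dC^k$,
  \[
    \int_{\dC^k}\Big(b(F)+\frac{C_1}{L^2}\sum_p|F_p|^2\Big)\e^{-(1+\kappa)|z|^2}\dd z\geq0 .
  \]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{le:loc}]
  We only use that $\chi$ is real, bounded and $1/L$-Lipschitz. After a
  dilation we may thus replace $\kappa$ by $0$. In this proof, inner products
  are those of $L^2(\e^{-|z|^2}\dd z)$, and $p=\{1,2\}$.

  Let $\cK$ be the closed subspace of functions $\Psi=w\,\phi(Z,y)$, with
  $\phi$ measurable in $Z$, and entire and antisymmetric in $y$. Multiplication
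  by $\chi=\chi(Z)$ preserves $\cK$. For any pair $q$, set
  $\Psi^q(z)=\mathrm{sgn}(\pi)\Psi(z_{\pi(1)},\ldots,z_{\pi(k)})$, where $\pi$
  is any permutation with $\pi(p)=q$. Note that $(F_p)^q=F_q$. Let $V_q$ be
  the orthogonal projection onto the functions which are linear in $w_q$, so
  that $V_qU=U_q$ for a polynomial $U$. We define bounded self-adjoint
  operators on $\cK$ by
  \[
    \langle W\Psi,\Psi'\rangle=\sum_{q:|p\cap q|=1}\langle\Psi^q,\Psi'\rangle,\qquad
    \langle W'\Psi,\Psi'\rangle=\sum_{q:p\cap q=\varnothing}\langle V_q\Psi,\Psi'\rangle,\qquad
    \sK=1+W+W'.
  \]
  The operator $W'$ is nonnegative and commutes with $\chi$. Under the law
  proportional to $|\Psi|^2\e^{-|z|^2}$, the variable $w$ is independent of
  $(Z,y)$, with the same density as under $\dP$, and Lemma \ref{le:density}
  applies to $y$ given $Z$. So $\Omega$ has mean at most $C$, and
  \eqref{eq:three} gives
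  \[
    \sum_{q:|p\cap q|=1}\int d_{pq}^2|\Psi^q||\Psi'|\e^{-|z|^2}\dd z\leq C\|\Psi\|\|\Psi'\|.
  \]
  Since $|\chi_p-\chi_q|\leq d_{pq}/L$, we obtain $\|W\|\leq C$ and
  $\|[\chi,\sK]\|\leq C/L$, uniformly in $k$.

  For $\Psi'\in\cK$ we have
  $\langle\sK F_p,\Psi'\rangle=\sum_q\langle F_q,\Psi'\rangle$, because $V_q$
  commutes with $V_p$ when $q$ is disjoint from $p$. In other words
  $\sK F_p=(\sH F)_p$. Let $E_+$ and $E_-$ be the spectral projections of
  $\sK$ on $[\gamma,\infty)$ and $(-\infty,\gamma/2]$. Decompose $F$ into
  eigenvectors of $\sH$. Those in the kernel do not contribute to $F_p$, so
  Lemma \ref{le:plane} shows that $F_p=E_+F_p$. As in the Davis--Kahan
  argument \cite{DK},
  \[
    E_-\chi E_+=\int_0^\infty\e^{t\sK}E_-[\chi,\sK]E_+\e^{-t\sK}\,\dd t
  \]
  has norm at most $C/L$. Since $\sK\geq-C$, we conclude that
  \[
    \big\langle(\sK-\tfrac\gamma2)\chi F_p,\chi F_p\big\rangle
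    \geq-C\|E_-\chi F_p\|^2\geq-CL^{-2}\|F_p\|^2 .
  \]
  Multiplying by $\binom k2$ gives the statement.
\end{proof}

\begin{lemma}[Restriction to a disc]\label{le:disc}
  For all $L\geq2$ and $\veps>0$ there is $R_0$ with the following property.
  Let $R\geq R_0$, $x\in\dC$, $k\geq2$, and let $F$ be antisymmetric and
  holomorphic in a neighborhood of the closure of $B(x,R)^k$. With
  $\theta(z)=\e^{-\kappa|z-x|^2}\IND_{|z-x|<R}$ and
  $Q=\sum_{i\leq k}(1+|z_i-x|^2)$, we have
  \[
    \int\Big(b(F)+\Big(\frac{C_1}{L^2}+\veps Q^2\Big)\sum_p|F_p|^2\Big)
    \prod_{i\leq k}\theta(z_i)\,\e^{-|z|^2}\dd z\geq0 .
  \]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{le:disc}]
  Multiplication by $\exp(-\bar x\sum_iz_i)$ commutes with $F\mapsto F_p$, so
  a translation reduces the proof to $x=0$. The left-hand side is then a
  rotation invariant Hermitian form, and we may assume that $F$ is a nonzero
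  homogeneous polynomial, of degree $d\geq\binom k2$.

  Suppose that $d<8/\veps$. There are finitely many such $(k,d)$. For each of
  them, the form depends only on $F_{\{1,2\}}$, which ranges over a
  finite-dimensional space. As $R\to\infty$ it converges to a form which is
  positive definite by Lemma \ref{le:loc}. So it is nonnegative for $R$ large.

  Suppose now that $d\geq8/\veps$, and take $R^2\geq\max(1,8/\veps)$. For the
  probability density proportional to $s^l\e^{-(1+\kappa)s}$ on $[0,R^2]$,
  integrating the derivative of $s^{l+1}(R^2-s)\e^{-(1+\kappa)s}$ shows that
  the mean of $s$ is at least
  \[
    \frac{(l+1)R^2}{l+2+2R^2}\geq\frac14\min(l,R^2).
  \]
  Expanding $F_p$ into monomials, we deduce that the mean of $Q$ with respect
  to $|F_p|^2\prod_i\theta(z_i)\e^{-|z|^2}$ is at least
  $\frac14\min(d,R^2)\geq2/\veps$. It remains to note that $Q^2\geq kQ$ and
  that $b(F)\geq-2k\sum_p|F_p|^2$.
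\end{proof}

\begin{lemma}[Lower bound]\label{le:lower}
  For every $L\geq2$ there is $R_1$ such that, for all $R\geq R_1$, all
  integers $m\geq4$, and all antisymmetric polynomials $F$ with $T(F)=1$,
  \[
    1+T_3+(1+o(1))T_4\geq\frac\gamma2-\frac CL-C\Big(\frac{R^2}m\Big)^{1/4}-o(1).
  \]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{le:lower}]
  We take $R>\max(R_0,3L)$, where $R_0$ comes from Lemma \ref{le:disc}, for a
  value of $\veps$ which depends only on $L$ and is fixed below.

  \emph{Step 1: freezing particles.} Fix $x\in\dC$. Call a particle
  \emph{far} if $|z_k-x|>6R$, and \emph{close} otherwise. Let $n_x$ be the
  number of close particles and $\Delta_x$ their Vandermonde product. Set
  \[
    \dd\nu^x=\IND_{n_x\leq m}|\Delta_x|^{2a}\,\dd\nu,\qquad
    g_x(z)=\prod_{k\text{ far}}\Big(1-\frac{z-x}{z_k-x}\Big)^{-a}.
  \]
  The function $g_x$ is holomorphic and nonvanishing on $B(x,6R)$. Given the
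  configuration, let $S$ be a random subset of $\{1,\ldots,N\}$ which contains
  each $i$ independently with probability $\theta(z_i)$. The particles of $S$
  lie in $B(x,R)$.

  Fix a value of $S$ and the positions of the particles outside $S$. As a
  function of $(z_i)_{i\in S}\in B(x,R)^S$, the density of $\nu^x$ is a
  constant multiple of $\prod_{i\in S}|g_x(z_i)|^2\e^{-|z_i|^2}$. We apply
  Lemma \ref{le:disc} in these variables to
  $\tilde F=F\prod_{i\in S}g_x(z_i)$. For $p=\{i,j\}\subset S$, and for
  $q\subset S$ disjoint from $p$,
  \[
    \frac{\tilde F_p}{\prod_{l\in S}g_x(z_l)}=M_p^xF_p,\qquad
    \frac{\tilde F_{pq}}{\prod_{l\in S}g_x(z_l)}=M_p^xM_q^xF_{pq},
  \]
  where
  \[
    M_p^x:=\frac{g_x(Z_p)^2}{g_x(z_i)g_x(z_j)}
    =\prod_{k\text{ far}}\Big(1-\frac{w_p^2}{(z_k-Z_p)^2}\Big)^a
  \]
  does not depend on $S$. We multiply the inequality by the above constant and
  by $\prod_{k\notin S}(1-\theta(z_k))$. We then integrate over the particles
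  outside $S$, sum over $S$, integrate over $x$, and divide by
  $c_L:=\int\chi^2=\pi L^2/6$. With $\theta_A=\prod_{i\in A}\theta(z_i)$, the
  result is
  \begin{equation}\label{eq:sum}
    (1-\tfrac\gamma2)A_2+A_3+A_4+A_0\geq0,
  \end{equation}
  where
  \begin{align*}
    A_2&=c_L^{-1}\sum_p\iint\theta_p\chi_p^2\,|M_p^xF_p|^2\,\dd\nu^x\dd x,\\
    A_3&=c_L^{-1}\sum_{|p\cap q|=1}\iint\theta_{p\cup q}\chi_p\chi_q\,
    M_p^xF_p\,\OL{M_q^xF_q}\,\dd\nu^x\dd x,\\
    A_4&=c_L^{-1}\sum_{p\cap q=\varnothing}\iint\theta_{p\cup q}\chi_p^2\,
    |M_p^xM_q^xF_{pq}|^2\,\dd\nu^x\dd x,\\
    A_0&=c_L^{-1}\sum_p\iint\theta_p\Big(\frac{C_1}{L^2}+\veps Q^*_p\Big)
    |M_p^xF_p|^2\,\dd\nu^x\dd x .
  \end{align*}
  Here $Q_p^*$ is the mean of $(\sum_{i\in S}(1+|z_i-x|^2))^2$ over $S$, given
  that $p\subset S$.

  Where $\theta_p\neq0$ and $n_x\leq m$, we have $\eta(w_p)=1$. The far
  particles then have $\zeta_k=1$, and the close ones lie within $7R$ of
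  $Z_p$. Hence the far factors cancel in the ratio $M_p^xF_p/G_p$, and both
  this ratio and $|\Delta_x|^{2a}$ are tame for $p$, uniformly in $x$.

  \emph{Step 2: the terms $A_2$, $A_0$ and $A_4$.} By the last remark and
  \eqref{eq:G}, we have $A_2\leq1+o(1)$. In $A_0$ the variable $x$ ranges over
  $B(Z_p,R)$ and $Q_p^*\leq C_R(n_p+2)^2$, so the tame factors again cost
  $o(1)$. Furthermore $\int\theta_p\,\dd x\leq\pi/(2\kappa)=\pi L^3/2$. The
  bounds on $\rho_1$ and $\rho_2$ give
  $\dE\int\theta_pQ_p^*\,\dd x\leq C_L$, independently of $R$. Choosing
  $\veps=L/C_L$, we get $A_0\leq C/L+o(1)$.

  On the support of $\theta_{p\cup q}$, the measure
  $|M_p^xM_q^x|^2|\Delta_x|^{2a}\dd\nu$ equals $\dd\nu_{pq}$ times the
  $2a$-th power of the product of the distances between close particles. In
  this product $w_p=w_q=0$, and the two vanishing distances are omitted. On
  $\{n_x\leq m\}$ this factor is at most $(12R)^{am^2}$. Hence
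  $A_4\leq(1+o(1))T_4$.

  \emph{Step 3: the term $A_3$.} With respect to $\dd\nu\,\dd x$, its
  integrand is $\theta_{p\cup q}\chi_p\chi_q\IND_{n_x\leq m}G_p\OL{G_q}$,
  multiplied by a factor which is tame for $p$ and by one which is tame for
  $q$. The product of these two factors differs from $1$ by at most
  \[
    (\e^{Aa\cL_p}-1)\e^{Aa\cL_q}+(\e^{Aa\cL_q}-1),
  \]
  for some $A=A(R,m)$. Since $\int\chi_p\chi_q\,\dd x\leq c_L$, the bound
  \eqref{eq:threeG} shows that replacing this product by $1$ costs $o(1)$.
  Next, $n_x\leq n_p+2$ where $\theta_p\neq0$, and
  $\dP(n+2>m)\leq CR^2/m$. By \eqref{eq:threeG} again, removing the indicator
  costs at most $C(R^2/m)^{1/4}+o(1)$. Finally,
  \[
    \Big|c_L^{-1}\int\theta_{p\cup q}\chi_p\chi_q\,\dd x-1\Big|\leq\frac{Cd_{pq}^2}L .
  \]
  This is clear if $d_{pq}^2\geq L$. Otherwise, on the support of $\chi_p$ the
  three particles lie within $3L<R$ of $x$, so that
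  $\theta_{p\cup q}\geq1-27/L$, while $|\chi_p-\chi_q|\leq d_{pq}/L$. A last
  use of \eqref{eq:threeG} gives
  \[
    |A_3-T_3|\leq\frac CL+C\Big(\frac{R^2}m\Big)^{1/4}+o(1).
  \]
  Inserting Steps 2 and 3 into \eqref{eq:sum} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:frac}]
  Different degrees are orthogonal for both $T$ and $\|\cdot\|^2$. The kernel
  of $T$ consists of the polynomials $\Delta^3S$ with $S$ symmetric: by
  \eqref{eq:vdm} the symmetric polynomial $F/\Delta$ must vanish at $w_p=0$,
  and it is even in $w_p$. It is therefore enough to prove that, in each
  degree, every nonzero eigenvalue $\lambda$ of $T$ is at least
  $\gamma/4=1/100$. We may assume that $\lambda\leq1$. Lemmas \ref{le:upper}
  and \ref{le:lower}, applied to an eigenvector, give
  \[
    \lambda\geq\frac\gamma2-\frac CL-\delta_R-C\Big(\frac{R^2}m\Big)^{1/4}-o(1).
  \]
  We choose $L$ large, then $R$, then $m$, and finally $a_0$ small, so that
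  each of the four error terms is at most $\gamma/16$ for $a\leq a_0$. None of
  these choices depends on $N$ or on the degree.
\end{proof}

\end{document}
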